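# SLE₆ is conformally removable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\kappa\in(4,6]$ the adjacency graph of the complementary components of chordal $\mathrm{SLE}_\kappa$ is almost surely connected. By a theorem of Kavvadias, Miller and Schoug, the curve is then conformally removable. In the non-simple regime both statements were known only for $\kappa\le\kappa_0\approx5.6158$, which excludes the percolation value $\kappa=6$. The proof combines exact formulas for the two stable processes attached to Brownian cone excursions with a self-improving inequality for an extinction exponent.

## 1. Introduction

Let $\eta$ be a chordal $\mathrm{SLE}_\kappa$ in the upper half-plane $\mathbb H$, with $\kappa\in(4,8)$. A *bubble* is a connected component of $\mathbb H\setminus\eta$. Two bubbles are *adjacent* if their boundaries meet. The curve is *conformally removable* if every homeomorphism of $\mathbb H$ that is conformal off $\eta$ is conformal on $\mathbb H$.

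Sheffield [She, Question 8] asked whether $\eta$ is removable. Duplantier, Miller and Sheffield [DMS, Question 11.2] asked whether the adjacency graph is connected.

**Previous results.**

- $\mathrm{SLE}_\kappa$ is removable for $\kappa<4$ [RS, JS] and for $\kappa=4$ [KMS1].
- Gwynne and Pfeffer [GP] proved that the graph is connected for $4<\kappa\le\kappa_0\approx5.6158$.
- Kavvadias, Miller and Schoug [KMS2, Theorem 1.1] proved that, for $\kappa\in(4,8)$, almost sure connectivity implies almost sure removability.
- Liu and Zhuang [LZ] proved that both properties fail for $\kappa$ close to $8$. They singled out the removability of $\mathrm{SLE}_6$, the scaling limit of critical percolation interfaces, as an open problem.

The recent paper [Liu] records removability as open for all other $\kappa\in(4,8)$.

**Theorem 1.** *For every $\kappa\in(4,6]$, the adjacency graph of the bubbles of $\mathrm{SLE}_\kappa$ is almost surely connected.*

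Combining this with [KMS2] gives the following.

**Corollary 2.** *For every $\kappa\in(4,6]$, and in particular for $\kappa=6$, the range of $\mathrm{SLE}_\kappa$ is almost surely conformally removable.*

In [DMS], $\mathrm{SLE}_\kappa$ is the interface in a conformal welding of two forests of stable looptrees filled with quantum discs. Any other solution of this welding problem differs from it by a homeomorphism that is conformal off $\eta$. So for $\kappa\in(4,6]$, which includes pure gravity, the solution is unique up to a conformal automorphism. We prove nothing for $\kappa>6$.

**Idea of the proof.** Our starting point is the work of Da Silva, Powell and Watson [DPW]. They describe the lengths of the regions cut out by $\mathrm{SLE}_6$ by combining the forward and backward cone excursions of planar Brownian motion. We use the same two objects to study how these regions touch. Write $\alpha=\kappa/4$ and $\theta=\pi/\alpha$.

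A bubble formed on one side of $\eta$ leaves contact points on the other side of the hull. A later bubble that swallows one of these contacts is adjacent to it. Gwynne and Pfeffer always follow the deepest contact, so the logarithm of the depth is a random walk. By Lemma 6 below, its drift is $2\pi\cot\pi\alpha+\theta\cot\theta$, which is negative at $\kappa=6$.

We follow the whole cluster of a bubble instead. Suppose we could use the contacts of *every* bubble that reaches the old boundary before the deepest contact is swallowed. The drift would then be $\pi\cot\pi\alpha$, which is nonnegative exactly when $\kappa\le6$.

By planarity, this is legitimate unless a sub-cluster dies out. We bound the cost of such deaths in terms of the extinction exponent $\zeta$ of the cluster itself. At $\kappa=6$ the gain and the cost are both of order $\zeta^2$, with coefficients at least $4.02$ and at most $3.991$ respectively. This rules out $\zeta>0$, and $\zeta=0$ forces survival.

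## 2. Setting and reduction

Fix $\kappa\in(4,6]$ and put
$$\alpha=\kappa/4,\qquad \varepsilon=\alpha-1\in(0,\tfrac12],\qquad \beta=2-\alpha\in[\tfrac12,1),\qquad \theta=\pi/\alpha\in[\tfrac{2\pi}3,\pi).$$

### 2.1 Three known inputs

**(A) The encoding** ([DMS, Corollary 1.19]; [GP, Theorem 2.1 and Example 2.3]). There are a parametrisation of $\eta$ and two i.i.d. $\alpha$-stable Lévy processes $L,R$, started at $0$ and with no positive jumps, with the following properties.

The bubbles correspond bijectively to the jump times of $L$ (*left bubbles*) and of $R$ (*right bubbles*). We identify a bubble with its jump time. For a right bubble $t$, put
$$\partial t=\{\sigma\in[0,t):\ R_u>R_\sigma\text{ for all }u\in(\sigma,t),\ \ R_t\le R_\sigma\}.$$
Then $\eta(\sigma)$ lies on the boundary of the bubble for every $\sigma\in\partial t$. The same holds for left bubbles, with $L$ in place of $R$.

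Let $(\mathcal F_t)$ be the usual augmented filtration of $(L,R)$.

**(B) Fluctuation theory** ([Ber1], [Ber2]). Let $\underline R$ be the running infimum of $R$, and let $\tau_a=\inf\{t:R_t<-a\}$. For fixed $a>0$, the process a.s. jumps strictly across $-a$ at $\tau_a$. Moreover $\mathbb E\,\tau_a^{s/\alpha}<\infty$ for $0\le s<\varepsilon$.

A right bubble $t$ is a *ladder bubble* if $R_t<\underline R_{t-}$, and similarly on the left. To a right ladder bubble attach
$$p=\underline R_{t-}-R_t,\qquad f=R_{t-}-\underline R_{t-}.$$
Indexed by local time, the pairs $(p,f)$ form a Poisson point process with intensity $(p+f)^{-1-\alpha}\,dp\,df$. The ladder height process is the sum of the $p$'s and is an $\varepsilon$-stable subordinator. Its overshoot over level $a$ has the law of $aO$, where $O$ has density
$$\frac{\sin\pi\varepsilon}{\pi}\,\frac{u^{-\varepsilon}}{1+u},\qquad u>0.\tag{1}$$

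Each right ladder bubble ends an excursion of $R-\underline R$, and these excursions fill almost all time. Given the pairs $(p,f)$, the time-reversed excursions $(R_{(t-u)-}-R_{t-})_u$ are independent. Each is a copy of $-R$ run until it hits $-f$.

**(C) Cone times** (see [DPW, §§3.1, 3.2, 4.1]). Let $W$ be a planar Brownian motion whose coordinates have equal variances and correlation $-\cos\theta$. Deleting its forward cone excursions gives a pair $X=(X^1,X^2)$ of independent copies of $-R$ [DMS, Proposition 1.13].

Le Gall [LG, Theorem 5.2] showed that the values of $-W$ at the simultaneous running infima of its coordinates form the closed range of a $\beta$-stable subordinator $\Xi=(\Xi^1,\Xi^2)$ in $[0,\infty)^2$. The law of $\Xi$ is symmetric in the two coordinates. By [LG, (5.f)], with the killing rate sent to $0$, its potential measure has density proportional to
$$U(l,r)=-\operatorname{Im}\,(l+e^{i\theta}r)^{-\alpha}.\tag{2}$$

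During a forward cone excursion both coordinates of $W$ stay above their initial values. Hence the values of $-X$ at the simultaneous running infima of $X$ form the same closed range.

The first passage processes of $X^1$ and $X^2$ are independent driftless subordinators, for which points are polar. So a.s. no positive time of simultaneous infimum is an endpoint of an excursion of either coordinate above its infimum. At such a time both coordinates are continuous and strictly below all their earlier values and left limits.

### 2.2 Contacts and clusters

Let $t$ be a right bubble and $u\ge t$. A time $\sigma\in\partial t$ is a *contact of $t$ alive at $u$* if $L>L_\sigma$ on $(\sigma,u]$. Its *depth* at time $u$ is $L_u-L_\sigma$. Contacts of left bubbles are defined symmetrically.

Write $t\to t'$ if $t<t'$ are bubbles on opposite sides and $\partial t\cap\partial t'\ne\emptyset$. By (A), such bubbles are adjacent.

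For a finite set $A\subset(0,\infty)$, the *cluster* of $A$ consists of the bubbles $\tau_a$, $a\in A$, and all bubbles reachable from them along arrows. Let $T(A)\in(0,\infty]$ be the supremum of the cluster. Put $T(\emptyset)=0$ and $T(x)=T(\{x\})$. By scaling, $T(x)$ has the law of $x^\alpha T(1)$.

Suppose a contact $\sigma$ of a right bubble $t$ is alive at a stopping time and is chosen from the past. Then $L$ later jumps across the level $L_\sigma$ at some bubble $t'$, and $t\to t'$. This has two consequences.

- **Markov inequality.** Let $B$ be a finite set of depths, at a finite stopping time $\tau$, of alive contacts of right bubbles in the cluster of $A$. Suppose $B$ is chosen using $\mathcal F_\tau$ and independent randomness. Then
$$T(A)\ge\widetilde T(B),\tag{3}$$
where $\widetilde T$ is the independent copy of $T$ built from the increments of $(R,L)$ after $\tau$.
- **$T(A)$ is a stopping time.** Up to a null set, $T(A)>u$ holds if and only if $\tau_{\max A}>u$ or some bubble $t\le u$ of the cluster has a contact alive at $u$.

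**Lemma 3 (planarity).** *Let $t$ be a right ladder bubble and $\sigma\in\partial t$. Suppose $t_1\to t_2$ and $t_1\le\sigma<t_2$. If $t_2$ is a right bubble, then $t_2=t$. If $t_2$ is a left bubble, then $t_1$ has a contact $\sigma'<\sigma$ that is alive at $\sigma$.*

*Proof.* Take $\sigma'\in\partial t_1\cap\partial t_2$, so that $\sigma'<\sigma$. If $t_2$ is a left bubble, then $L>L_{\sigma'}$ on $(\sigma',\sigma]$, as claimed.

If $t_2$ is a right bubble, then $R>R_{\sigma'}$ on $(\sigma',\sigma]$, and hence on $(\sigma',t)$. Since $t$ is a ladder bubble, $R_t<R_{\sigma'}$. Therefore $t_2=t$. ∎

Sections 3–7 prove the following.

**Proposition 4.** *$T(1)=\infty$ almost surely.*

*Proof of Theorem 1 from Proposition 4.* Let $t$ be a right bubble. There are rationals $u<t$ and $a>0$ with $R_t<R_u-a<\inf_{[u,t)}R$. Then $t$ is the bubble $\tau_a$ of the process shifted at $u$. By Proposition 4, scaling and symmetry, a.s. every bubble leads along arrows to arbitrarily late bubbles.

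Call $\sigma>0$ a *gate* if $\sigma\in\partial t\cap\partial t'$ for a right ladder bubble $t$ and a left ladder bubble $t'$. A gate exists with positive probability. Indeed, $\tau_1$ has a contact $\sigma>0$ by Lemma 5 below, and the overshoot of $L$ below $L_\sigma$ has unbounded conditional law.

By scaling, the probability that there is a gate after time $M$ does not depend on $M>0$. So arbitrarily late gates exist with positive probability. This event is scale invariant, and scaling acts ergodically on a stable process. Hence it has probability one.

Given two bubbles, take a gate later than both. By Lemma 3 and its mirror image, each of the two bubbles leads to $t$ or to $t'$. These two bubbles are adjacent. ∎

## 3. Exact laws

For $0\le a\le x$ with $x>0$, consider the right ladder bubbles in $[\tau_a,\tau_x]$. Define:

- $F(a,x)$, the sum of their values $f$;
- $\ell(a,x)$, the largest depth of any of their contacts alive at $\tau_x$.

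Thus $\ell(x,x)$ uses only the bubble $\tau_x$, while $\ell(0,x)$ uses all right ladder bubbles up to $\tau_x$.

Write $F$ for a variable with the law of $F(0,1)$. Let $l(r)$ be the largest first coordinate of a point of the closed range of $\Xi$ whose second coordinate is at most $r$. By scaling, $l(r)$ has the law of $r\,l(1)$.

**Lemma 5.** *Fix $x>0$. From $\mathcal F_{\tau_x}$ and independent randomness one can construct a copy of $\Xi$, independent of the pairs $(p,f)$, with the following properties.*

1. *For each $a\in[0,x]$, a.s. $\ell(a,x)=l(F(a,x))$, and this depth is attained.*
2. *A.s. every point $(l,r)$ of the range of $\Xi$ with $0<r<F(x,x)$ gives a contact of $\tau_x$, alive at $\tau_x$, of depth $l$.*

*Proof.* Put $X^1_u=L_{(\tau_x-u)-}-L_{\tau_x}$. Let $X^2$ be the concatenation of the reversed excursions in (B), from the last one before $\tau_x$ back to the first.

The corresponding intervals of lengths $f$ tile $[0,F(0,x)]$ up to a null set. Given the pairs $(p,f)$, the excursions of $X^2$ above its infimum are therefore Poisson on the whole interval. So $X^2$ is a copy of $-R$ run until it hits $-F(0,x)$. Extend $X^1$ and $X^2$ independently. We obtain independent copies of $-R$ that are independent of the pairs $(p,f)$, and (C) provides $\Xi$.

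By the definitions, the contacts of a ladder bubble that are alive at $\tau_x$ are the times $\tau_x-u$ such that $u>0$ is a simultaneous infimum of $X$ and $-X^2_u$ lies in that bubble's tile. The depth of such a contact is $-X^1_u$. This gives (2) of the lemma.

For (1) of the lemma, note that the second coordinate of the last point of the range below level $F(a,x)$ has a conditional density. So it a.s. lies in the interior of a tile. ∎

Define
$$P(s)=\frac{\theta\sin\pi s}{\pi\sin\theta s},\qquad J(s)=\frac{\sin\theta(1+s)}{\sin\theta},\qquad S(s)=\frac{\sin\pi\varepsilon}{\sin\pi(\varepsilon-s)}.$$
We omit the argument when it is $s$.

**Lemma 6.** *Let $0<s<\varepsilon$. Then $F(x,x)$ has the law of $xO$, and*
$$\mathbb E\,O^s=S,\qquad \mathbb E\,F^s=\frac PJ,\qquad \mathbb E\,F^{s-1}=\frac{P(s)}{J(-s)},\qquad \mathbb E\,l(1)^s=JS.$$
*Consequently*
$$\Lambda_0(s):=\mathbb E\,\ell(0,1)^s=PS,\qquad \Lambda_1(s):=\mathbb E\,\ell(1,1)^s=JS^2.$$
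*Moreover, put $G(a,x)=\mathbb E\,\ell(a,x)^s$. For $0\le a\le b\le x$, with $O$ and $F$ independent,*
$$G(a,x)-G(b,x)=JS\int_a^b s\,\mathbb E\big[(yO+(x-y)F)^{s-1}\big]\,dy.\tag{4}$$

*Proof.* **The law of $F(x,x)$.** Let $\nu$ be the potential measure of the ladder height process. Its Lévy density is $p^{-\alpha}/\alpha$, so its overshoot over level $y$ has density
$$k_y(u)=\int_0^y\nu(dg)\,\frac{(y-g+u)^{-\alpha}}{\alpha}.$$
By the compensation formula, $F(x,x)$ has density
$$\int_0^x\nu(dg)\int_{x-g}^\infty(p+u)^{-1-\alpha}\,dp=k_x(u).$$
So $F(x,x)$ has the law of $xO$. Formula (1) gives $\mathbb E\,O^s=S$.

**Moments of $F$.** The Laplace exponent of the pairs $(p,f)$ is proportional to $\Phi(\lambda,\mu)=(\lambda^\alpha-\mu^\alpha)/(\lambda-\mu)$.

Mark each ladder bubble red with probability $1-e^{-\lambda p}$, and independently blue with probability $1-e^{-f}$. The first red bubble is the first passage over an independent exponential level of rate $\lambda$. Computing in two ways the probability that a blue mark comes no later than the first red one gives
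$$\mathbb E\,\frac F{\lambda+F}=\frac{\Phi(0,1)}{\Phi(\lambda,1)}=\frac{1-\lambda}{1-\lambda^\alpha}.$$
Integrating against $\lambda^{s-1}d\lambda$ gives
$$\frac{\pi}{\sin\pi s}\,\mathbb E\,F^s=\theta\big(\cot\theta s-\cot\theta(1+s)\big),$$
that is, $\mathbb E\,F^s=P/J$. Differentiating the previous identity at $\lambda=0$ gives $\mathbb E\,F^{-1}=1$. So the formula continues analytically to exponents in $(-1,\varepsilon)$, which yields the stated value of $\mathbb E\,F^{s-1}$.

**Moments of $l(1)$.** The last point of the range of $\Xi$ with $r\le1$ has density proportional to $U(l,r)(1-r)^{-\beta}$. By (2),
$$\int_0^\infty l^s\,U(l,r)\,dl=r^{s-\varepsilon}\sin(\theta(1+s))\,\mathrm B(1+s,\varepsilon-s).$$
Integrating in $r$ multiplies this coefficient by $\mathrm B(1+s-\varepsilon,\varepsilon)$. By the reflection formula, the result is a constant times $\sin\theta(1+s)/\sin\pi(\varepsilon-s)$. Normalising at $s=0$ gives $JS$. By Lemma 5,
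$$G(a,x)=JS\cdot\mathbb E\,F(a,x)^s.$$

**Formula (4).** We have
$$F(a,x)^s-F(b,x)^s=\sum\int_0^f s\,(u+F')^{s-1}\,du.$$
The sum is over the ladder bubbles $t$ with $y:=-R_t\in(a,b]$, and $F'$ is the sum of the values $f$ over $(t,\tau_x]$.

Given the past, $F'$ has the law of $(x-y)F$. By compensation, the expected number of ladder bubbles with $-R_t\in dy$ and $f>u$ is $k_y(u)\,dy$. Since $k_y$ is the density of $yO$, formula (4) follows. ∎

From now on put
$$m=1.21,\qquad K=6/5,\qquad \Omega=\Omega(s)=m\,s\,\Lambda_0(s).$$

**Lemma 7.** *For $0<s<\varepsilon$,*
$$S\ge\frac1{\cos\pi s},\qquad \Lambda_0\ge e^{4.02s^2},\qquad \Lambda_1\ge e^{-ms}\Lambda_0.$$

*Proof.* Since $\varepsilon\le\frac12$, we have $1/S=\cos\pi s-\cot(\pi\varepsilon)\sin\pi s\le\cos\pi s$.

Next use $\log(\tan y/y)\ge y^2/3$ and $\log(y/\sin y)\ge y^2/6$, valid for $0<y<\pi/2$. They give
$$\Lambda_0\ge\frac{\tan\pi s}{\pi s}\cdot\frac{\theta s}{\sin\theta s}\ge\exp\Big(\Big(\frac{\pi^2}3+\frac{\theta^2}6\Big)s^2\Big).$$
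The coefficient is at least $11\pi^2/27>4.02$.

For the last bound, $\theta(1+s)=\pi-\theta(\varepsilon-s)$ gives $JS=P(\varepsilon)/P(\varepsilon-s)$. By Euler's product for the sine,
$$g(y):=-\log P(y)=\sum_{k,n\ge1}\frac{(1-\alpha^{-2k})\,y^{2k}}{k\,n^{2k}}.$$
So $g$ is nonnegative and convex on $[0,1)$, and $g'(\varepsilon)$ increases with $\alpha$. At $\alpha=3/2$ it equals $2\pi/(3\sqrt3)=1.2091\ldots<m$. Therefore
$$\log(\Lambda_1/\Lambda_0)=g(s)+g(\varepsilon-s)-g(\varepsilon)\ge-ms.\qquad∎$$

The next lemma bounds the cost of losing the ladder bubbles in a stretch of length $y$ that ends at distance $z$ from the target.

**Lemma 8.** *Let $0<s<\varepsilon$, $y>0$ and $b,z\ge0$. Put $x=b+y+z$. Then*
$$G(b,x)-G(b+y,x)\le\Omega\,y^s\Big(\frac y{y+Kz}\Big)^{1-s}.$$

*Proof.* By (4), the left side equals
$$JS\int_0^y s\,\mathbb E\big[((b+u)O+(y+z-u)F)^{s-1}\big]\,du.$$
This decreases in $b$, so we may take $b=0$.

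Put $v=y/(y+Kz)$. By scaling, the expression is then $(y+z)^sD(v)$ for a function $D$ with $D(0)=0$. Since $y/(y+z)=Kv/(1+(K-1)v)$,
$$D'(v)=JS\,sK\,(1+(K-1)v)^{-1-s}\,\mathbb E\big[(KvO+(1-v)F)^{s-1}\big].$$
For fixed $O$ and $F$ this is log-convex in $v$, so $D'$ is convex. Since $\theta>\pi/2$, we have $J(s)\le J(-s)$. Lemma 6 then gives
$$D'(0)=Ks\Lambda_0\,\frac{J(s)}{J(-s)}<\Omega.$$

A convex function that starts below $\Omega$ crosses $\Omega$ at most once. So $D(v)-\Omega v$ is maximal on $[0,1]$ at an endpoint. By Lemma 7, $D(1)=\Lambda_0-\Lambda_1\le\Omega$. Hence $D(v)\le\Omega v$. Finally, $(y+z)v\le y$. ∎

## 4. One step for a finite set

Let $A=\{a_1<\dots<a_n=x\}$ and $a_0=0$. Put $T_0=0$ and, for $1\le i\le n$,
$$y_i=a_i-a_{i-1},\qquad z_i=x-a_i,\qquad v_i=\frac{y_i}{y_i+Kz_i},\qquad T_i=T(\{a_1,\dots,a_i\}).$$
Let $E_i=\{T_{i-1}<\tau_{a_i}\}$. This is the event that the cluster of the first $i-1$ points dies before $a_i$ is swallowed. On $E_i$ put $Y_i=R_{T_{i-1}}+a_i$.

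**Lemma 9.** *Let $0<s<\varepsilon$. At time $\tau_x$, some right bubble in the cluster of $A$ has an alive contact of $\mathcal F_{\tau_x}$-measurable depth $x'\ge\ell(x,x)$, with*
$$\mathbb E\,(x')^s+\Omega\sum_{i=1}^n v_i^{1-s}\,\mathbb E[Y_i^s;E_i]\ \ge\ \Lambda_0\,x^s.$$

*Proof.* For $0\le i\le n$ put $\ell_i=\ell(a_i,x)$, and let $\sigma_i$ be the contact attaining this depth. Call $i\ge1$ *good* if $\sigma_i\in\partial\tau_{a_i}$ or $T_i>\sigma_i$. The index $n$ is good. Let $j$ be the smallest good index.

We claim that the cluster has an alive contact of depth $x'\ge\ell_j$. This is clear if $\sigma_j\in\partial\tau_{a_j}$.

Otherwise $\sigma_j$ belongs to a later ladder bubble $t$, and $\tau_{a_j}\le\sigma_j<T_j$. So the cluster contains an arrow $t_1\to t_2$ with $t_1\le\sigma_j<t_2$. By Lemma 3 there are two cases. Either $t$ is in the cluster, or $t_1$ has an earlier contact alive at $\sigma_j$. In the second case that contact is still alive at $\tau_x$ and is deeper than $\sigma_j$. This proves the claim, and so
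$$\ell_0^s-(x')^s\le\sum_{i=1}^j(\ell_{i-1}^s-\ell_i^s).\tag{5}$$

On $E_i$, put $b=R_{T_{i-1}}-\underline R_{T_{i-1}}$ and $y=Y_i-b$. Since $T_{i-1}\ge\tau_{a_{i-1}}$, we have $0\le y\le y_i$. Let $\tilde\ell$ be defined like $\ell$ from the increments after the stopping time $T_{i-1}$, and set
$$\Delta_i=\mathbf 1_{E_i}\Big(\tilde\ell(b,\,Y_i+z_i)^s-\tilde\ell(Y_i,\,Y_i+z_i)^s\Big)\ge0.$$
By the strong Markov property and Lemma 8,
$$\mathbb E\,\Delta_i\le\Omega\,v_i^{1-s}\,\mathbb E[Y_i^s;E_i].\tag{6}$$

Now let $i\le j$. Then $T_{i-1}\le\sigma_{i-1}$, because $i-1$ is either $0$ or not good. Suppose $\ell_{i-1}>\ell_i$. Then $\sigma_{i-1}$ belongs to a ladder bubble strictly before $\tau_{a_i}$, so $E_i$ occurs.

The original ladder bubbles after $T_{i-1}$ are exactly the ladder bubbles of the shifted process from its passage below $-b$ onwards. Since $\sigma_{i-1}\ge T_{i-1}$,
$$\tilde\ell(b,Y_i+z_i)\ge\ell_{i-1},\qquad \tilde\ell(Y_i,Y_i+z_i)\le\ell_i.$$
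So the $i$-th term of (5) is at most $\Delta_i$. Take expectations and use (6). ∎

## 5. The extinction exponent

Define
$$\zeta=\sup\{s\ge0:\ \mathbb E\,T(1)^{s/\alpha}<\infty\},$$
with the convention $\infty^0=1$.

For $0<s<\zeta$, inequality (3) with $B=\{\ell(1,1)\}$ gives
$$\mathbb E\,T(1)^{s/\alpha}\ge\mathbb E\,\ell(1,1)^s\cdot\mathbb E\,T(1)^{s/\alpha},$$
so $\mathbb E\,\ell(1,1)^s\le1$. Since $\Lambda_1(s)\to\infty$ as $s\uparrow\varepsilon$, we get $\zeta<\varepsilon$. If $\zeta>0$, we also get $\Lambda_1(\zeta)\le1$. Lemma 7 then gives
$$e^{4.02\zeta^2}\le\Lambda_0(\zeta)\le e^{m\zeta},\qquad\text{so}\qquad \zeta<0.301.\tag{7}$$

We now build set functions that are asymptotically homogeneous of degree $\zeta$. The device is in the spirit of Patterson [Pat]. Proving survival through an inequality over all finite sets is in the spirit of Holley and Liggett [HL].

For $N\ge1$, put $s_+=\zeta+1/N$ and $s_-=(1-1/N)\zeta$. Choose $M_N$ so that
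$$\gamma_N:=\mathbb E\min\big(T(1)^{s_+/\alpha},\,M_NT(1)^{s_-/\alpha}\big)\ge N.$$
This is possible, and $\gamma_N$ is finite, by the definition of $\zeta$. Define
$$\phi_N(t)=\gamma_N^{-1}\min\big(t^{s_+/\alpha},M_Nt^{s_-/\alpha}\big),\qquad h_N(A)=\mathbb E\,\phi_N(T(A)).$$
The function $h_N$ is finite and increasing on finite sets. In the notation of Section 4, put
$$\delta_i^N=h_N(\{a_1,\dots,a_i\})-h_N(\{a_1,\dots,a_{i-1}\})\ge0.$$

**Lemma 10.**

1. *$h_N(\{x\})\to x^\zeta$ for every $x>0$.*
2. *$h_N(A)\ge\mathbb E\,h_N(B)$ whenever $B$ is as in (3).*
3. *$\liminf_N\delta_i^N\ge\mathbb E[Y_i^\zeta;E_i]$.*

*Proof.* The ratio $\phi_N(x^\alpha t)/\phi_N(t)$ lies between $x^{s_-}$ and $x^{s_+}$, which gives the first claim. The second follows from (3).

For the third, work on $E_i$. There $T_{i-1}\le\tau_x$ and $T_i\ge\widetilde T(Y_i)$, where $\widetilde T$ is built from the increments after $T_{i-1}$. Hence
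$$\delta_i^N\ge\mathbb E[h_N(\{Y_i\});E_i]-\mathbb E\,\phi_N(\tau_x).$$
The last term tends to $0$, because $\zeta<\varepsilon$ and $\gamma_N\to\infty$. Apply the first claim and Fatou's lemma. ∎

**Lemma 11.** *If $\zeta=0$, then $T(1)=\infty$ almost surely.*

*Proof.* Fix $M>1$. By Lemma 5, the bubble $\tau_1$ has contacts of arbitrarily small depth. Choose two depths $a<b$ with $b/a\ge M$. By Lemma 10, Fatou's lemma and scaling,
$$1=\lim_N h_N(\{1\})\ge\mathbb E\liminf_N h_N(\{a,b\})\ge1+\mathbb P(T(1)<\tau_M).$$
So $T(1)\ge\tau_M$ a.s. Let $M\to\infty$. ∎

It remains to show that $\zeta>0$ is impossible.

## 6. The self-improving inequality

Assume $\zeta>0$. From now on $\Lambda_0$, $S$ and $\Omega$ are evaluated at $s=\zeta$. Put
$$\vartheta=\frac\Omega{1+\Omega},\qquad \Psi_N(A)=\sum_i(1-v_i^{1-\zeta})\,\delta_i^N.$$
Then $0\le\Psi_N\le h_N$, and $\Psi_N$ vanishes on singletons.

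Adding a new largest point to $A$ leaves the old increments $\delta_i^N$ unchanged and decreases the old weights $v_i$. So it does not decrease $\Psi_N$.

Define
$$c=\inf_A\ (\max A)^{-\zeta}\,\liminf_N\big[h_N(A)-\vartheta\Psi_N(A)\big],\tag{8}$$
where $A$ ranges over nonempty finite sets. By Lemma 10,
$$0<1-\vartheta\le c\le1.$$

### 6.1 The value of a sample of contacts

Let $H$ be the Laplace exponent of $\Xi$, with time normalised so that $H(1,0)=H(0,1)=1$. By stability,
$$H(\lambda,\mu)=\int(\lambda w_1+\mu w_2)^\beta\,\varsigma(dw)\tag{9}$$
for a finite measure $\varsigma$ on the directions of the quadrant.

Let $u_1<u_2<\cdots$ be a Poisson process of rate $n$, and let $\mathbf e_1,\mathbf e_2$ be standard exponential variables. Take these and $\Xi$ all independent. For $\lambda\ge0$ and $\mu>0$, define the finite set
$$A_n(\lambda,\mu)=\{\Xi^1_{u_k}:\ \lambda\,\Xi^1_{u_k}<\mathbf e_1,\ \ \mu\,\Xi^2_{u_k}<\mathbf e_2\}.$$
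Put
$$\psi(\lambda,\mu)=\liminf_n\liminf_N\mathbb E\,h_N(A_n(\lambda,\mu)),$$
$$\chi(\lambda,\mu)=\liminf_n\liminf_N\mathbb E\,\Psi_N(A_n(\lambda,\mu)).$$

**Lemma 12.** *Let*
$$C=\frac{\Gamma(\beta+\zeta)}{\Gamma(\beta)},\qquad \rho=\frac{\sin\pi\zeta}{\pi\zeta}\,e^{-1.911\zeta}.$$
*Then, for every $\mu>0$,*
$$\chi(0,\mu)\ge\frac{c\,C\rho}{1-\vartheta\rho}\,\mu^{-\zeta}.$$

*Proof.* Fix $(\lambda,\mu)$ and write $H_t=H(\lambda+t,\mu)$.

The points of $A_n(\lambda,\mu)$ are the positions of a killed random walk. Its defective step law has Laplace transform $t\mapsto n/(n+H_t)$. So the set is nonempty with probability $p_n=n/(n+H_0)$. Summing a geometric series shows that, given that it is nonempty, its maximum has the law of a variable $Z$ with
$$\mathbb E\,e^{-tZ}=H_0/H_t.$$
This law does not depend on $n$.

**Step 1: a lower bound for $\psi$.** Since $\beta<1$, formula (9) and the reverse Minkowski inequality give $H_t^{1/\beta}\ge H_0^{1/\beta}+t$. Hence
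$$\mathbb E\,e^{-tZ}\le\big(1+tH_0^{-1/\beta}\big)^{-\beta}.$$
The right side is the Laplace transform of a gamma variable of shape $\beta$. Since $z^\zeta$ is a positive mixture of the functions $1-e^{-tz}$, we obtain $\mathbb E\,Z^\zeta\ge CH_0^{-\zeta/\beta}$. By (8) and Fatou's lemma,
$$\psi(\lambda,\mu)\ge c\,C\,H(\lambda,\mu)^{-\zeta/\beta}+\vartheta\,\chi(\lambda,\mu).\tag{10}$$

**Step 2: a lower bound for $\chi$.** Let $V$ have the $\mathrm{Beta}(1-\zeta,\zeta)$ law, so that $\mathbb E(1+tV)^{-1}=(1+t)^{\zeta-1}$. Let $\mathbf e$ be a standard exponential variable. Take $V$, $\mathbf e$ and $Z$ independent of each other and of everything else, and put
$$\lambda'=\frac{\mathbf e}{KVZ}.$$
Then, for $y>0$,
$$\mathbb E\Big(\frac y{y+KZ}\Big)^{1-\zeta}=\mathbb E\,\frac y{y+KVZ}=1-\mathbb E\,e^{-\lambda'y}.$$

Condition on the first $i$ points of the walk, which determine $\delta_i^N$. The remaining length $z_i$ is $0$ with probability $1-p_n$, and otherwise is a copy of $Z$. Using $y_i\le a_i$, we get
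$$\mathbb E\,\Psi_N(A_n(\lambda,\mu))=p_n\,\mathbb E\sum_ie^{-\lambda'y_i}\delta_i^N\ge p_n\,\mathbb E\sum_ie^{-\lambda'a_i}\delta_i^N.$$

The last sum is the conditional mean of $h_N$ for the set truncated at an independent exponential level of rate $\lambda'$. Given $\lambda'$, the truncated set has the law of $A_n(\lambda+\lambda',\mu)$. Applying Fatou's lemma twice gives
$$\chi(\lambda,\mu)\ge\mathbb E\,\psi(\lambda+\lambda',\mu).\tag{11}$$

**Step 3: the effect of the truncation.** Put $\xi=\mathbf e/Z$. Since $\mathbb P(\xi>t)=H_0/H_t$, the variable $Q=H_0/H_\xi$ is uniform on $(0,1)$.

Put $q=K^{-\beta}$. By concavity, for $a,b\ge0$,
$$(a+b/K)^\beta-a^\beta=q\big((Ka+b)^\beta-(Ka)^\beta\big)\le q\big((a+b)^\beta-a^\beta\big).$$
Together with (9) and $V\le1$, this gives
$$H_{\lambda'}\le V^{-\beta}H_{\xi/K}\le V^{-\beta}H_0\,(1-q+q/Q).$$

Now $\mathbb E\,V^\zeta=\sin(\pi\zeta)/(\pi\zeta)$. Also, since $\beta\ge\frac12$,
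$$\frac1\beta\,\mathbb E\log(1-q+q/Q)=\frac1\beta\cdot\frac{q\log(1/q)}{1-q}\le\frac{\sqrt q}\beta\le2K^{-1/4}<1.911.$$
By independence and Jensen's inequality,
$$\mathbb E\,H(\lambda+\lambda',\mu)^{-\zeta/\beta}\ge\rho\,H(\lambda,\mu)^{-\zeta/\beta}.\tag{12}$$

**Step 4: iteration.** Suppose $\psi\ge kH^{-\zeta/\beta}$ everywhere, for some $k\ge0$. Then (11) and (12) give $\chi\ge k\rho H^{-\zeta/\beta}$. By (10), the bound on $\psi$ then holds with $cC+\vartheta\rho k$ in place of $k$.

Iterating from $k=0$ gives the bound with $k=cC/(1-\vartheta\rho)$. Since $H(0,\mu)=\mu^\beta$, the lemma follows. ∎

### 6.2 Closing the inequality

**Lemma 13.** *If $\zeta>0$, then*
$$1-\frac1{\Lambda_0}\ \le\ m\zeta\left(1-\frac{4^{-\zeta}S\rho}{1+\Omega(1-\rho)}\right).\tag{13}$$

*Proof.* Let $A$ be a finite set with maximum $x$. Take $x'$ from Lemma 9 and $\Xi$ from Lemma 5. With an independent Poisson process $(u_k)$ of rate $n$, put
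$$A_n'=\{\Xi^1_{u_k}:\ \Xi^2_{u_k}<F(x,x)\},\qquad B=A_n'\cup\{x'\}.$$
The points of $A_n'$ are depths of contacts of $\tau_x$, so $B$ is admissible in (3). Also $\max B=x'$ and $\Psi_N(B)\ge\Psi_N(A_n')$.

Write $h_N=(h_N-\vartheta\Psi_N)+\vartheta\Psi_N$, where both terms are nonnegative. Lemma 10, (8) and Fatou's lemma give
$$\liminf_Nh_N(A)\ge c\,\mathbb E\,(x')^\zeta+\vartheta\liminf_N\mathbb E\,\Psi_N(A_n').$$

The density (1) is completely monotone. So $F(x,x)$ has the law of $\mathbf e_2/\mu$ for an independent random rate $\mu$, and Lemma 6 gives
$$\mathbb E\,\mu^{-\zeta}=\frac{x^\zeta S}{\Gamma(1+\zeta)}.$$
Since $F(x,x)$ is independent of $\Xi$, the set $A_n'$ has the law of $A_n(0,\mu)$.

The ratio $C/\Gamma(1+\zeta)$ is the $\zeta$-th moment of the $\mathrm{Beta}(\beta,1-\beta)$ law. The mean logarithm of this law is $(\Gamma'/\Gamma)(\beta)-(\Gamma'/\Gamma)(1)$, which is at least $-\log4$ for $\beta\ge\frac12$. By Jensen's inequality, $C/\Gamma(1+\zeta)\ge4^{-\zeta}$.

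Let $n\to\infty$, and use Fatou's lemma and Lemma 12:
$$\liminf_Nh_N(A)\ge c\,\mathbb E\,(x')^\zeta+c\,\frac{\vartheta\,4^{-\zeta}S\rho}{1-\vartheta\rho}\,x^\zeta.\tag{14}$$

By the definition of $\Psi_N$,
$$(1+\Omega)\big[h_N(A)-\vartheta\Psi_N(A)\big]=h_N(A)+\Omega\sum_iv_i^{1-\zeta}\delta_i^N.$$
Bound the first term by (14) and the second by Lemma 10. Then use $c\le1$ and Lemma 9. This gives
$$(1+\Omega)\liminf_N\big[h_N(A)-\vartheta\Psi_N(A)\big]\ge c\left(\Lambda_0+\frac{\vartheta\,4^{-\zeta}S\rho}{1-\vartheta\rho}\right)x^\zeta.$$

Divide by $x^\zeta$, take the infimum over $A$, and cancel $c>0$:
$$1+\Omega\ge\Lambda_0+\frac{\Omega\,4^{-\zeta}S\rho}{1+\Omega(1-\rho)}.$$
Since $\Omega=m\zeta\Lambda_0$, dividing by $\Lambda_0$ and rearranging gives (13). ∎

## 7. End of the proof

Suppose $\zeta>0$. We show that (13) fails. By (7), $\zeta<0.301$.

**The left side.** By Lemma 7, $\Lambda_0\ge1+4.02\zeta^2$. By (7), $4.02\zeta^2\le1.21\zeta$. Hence
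$$1-\frac1{\Lambda_0}\ge\frac{4.02\,\zeta^2}{1+1.21\,\zeta}.\tag{15}$$

**The right side.** By (7) and the definition of $\rho$,
$$\Omega\le1.21\,\zeta\,e^{1.21\cdot0.301}\le1.742\,\zeta,\qquad 1-\rho\le1.911\,\zeta+\frac{\pi^2}6\zeta^2\le2.407\,\zeta.$$
So $1+\Omega(1-\rho)\le e^{4.2\zeta^2}$.

Next, $S\ge1/\cos\pi\zeta$ and $\log4+1.911<3.298$. Therefore
$$4^{-\zeta}S\rho\ge e^{-3.298\zeta}\,\frac{\tan\pi\zeta}{\pi\zeta}\ge e^{-3.298\zeta+3.28\zeta^2}.$$

The fraction on the right of (13) is thus at least $e^{-w}$, where $w=3.298\,\zeta+0.92\,\zeta^2$. Since $1-e^{-w}\le w/(1+w/2)$, the right side of (13) is at most
$$\frac{3.991\,\zeta^2\,(1+0.28\,\zeta)}{1+1.649\,\zeta}.\tag{16}$$

**Comparison.** For $\zeta<0.301$,
$$(1+0.28\,\zeta)(1+1.21\,\zeta)\le1+1.6\,\zeta.$$
Since $3.991<4.02$, the quantity (16) is strictly smaller than the right side of (15). This contradicts (13).

Therefore $\zeta=0$, and Lemma 11 gives $T(1)=\infty$ almost surely. This proves Proposition 4, and with it Theorem 1 and Corollary 2. ∎

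## References

- **[Ber1]** J. Bertoin, An extension of Pitman's theorem for spectrally positive Lévy processes, *Ann. Probab.* 20 (1992).
- **[Ber2]** J. Bertoin, *Lévy Processes*, Cambridge University Press, 1996, Chapters III and VI–VIII.
- **[DPW]** W. Da Silva, E. Powell, A. Watson, Growth-fragmentations, Brownian cone excursions and SLE₆ explorations of a quantum disc, arXiv:2501.03010.
- **[DMS]** B. Duplantier, J. Miller, S. Sheffield, Liouville quantum gravity as a mating of trees, *Astérisque* 427 (2021).
- **[GP]** E. Gwynne, J. Pfeffer, Connectivity properties of the adjacency graph of SLE$_\kappa$ bubbles for $\kappa\in(4,8)$, *Ann. Probab.* 48 (2020), 1495–1519.
- **[HL]** R. Holley, T. M. Liggett, The survival of contact processes, *Ann. Probab.* 6 (1978).
- **[JS]** P. W. Jones, S. K. Smirnov, Removability theorems for Sobolev functions and quasiconformal maps, *Ark. Mat.* 38 (2000).
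- **[KMS1]** K. Kavvadias, J. Miller, L. Schoug, Conformal removability of SLE₄, arXiv:2209.10532.
- **[KMS2]** K. Kavvadias, J. Miller, L. Schoug, Conformal removability of non-simple Schramm–Loewner evolutions, arXiv:2302.10857.
- **[LG]** J.-F. Le Gall, Mouvement brownien, cônes et processus stables, *Probab. Theory Related Fields* 76 (1987).
- **[Liu]** H. Liu, Conformal non-removability of the Brownian graph, arXiv:2610.00798.
- **[LZ]** H. Liu, Z. Zhuang, Schramm–Loewner evolution contains a topological Sierpiński carpet when $\kappa$ is close to 8, arXiv:2506.09609.
- **[Pat]** S. J. Patterson, The limit set of a Fuchsian group, *Acta Math.* 136 (1976).
- **[RS]** S. Rohde, O. Schramm, Basic properties of SLE, *Ann. of Math.* 161 (2005).
- **[She]** S. Sheffield, Conformal weldings of random surfaces: SLE and the quantum gravity zipper, *Ann. Probab.* 44 (2016), 3474–3545.
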